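\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\pt}{{\rm pt}}

\title{Franks' dichotomy for all symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the homological Hofer--Zehnder conjecture for every closed symplectic four-manifold and every Hamiltonian diffeomorphism, degenerate or not. More precisely, if a Hamiltonian diffeomorphism has finitely many periodic points, then the manifold is a rational surface and the homological count of fixed points equals the total Betti number. In dimension four this removes the toric hypothesis from a theorem of Bai and Xu. It also proves the Conley conjecture for all non-rational four-manifolds.
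\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Franks \cite{Fr} proved that a Hamiltonian diffeomorphism of $S^2$ with more than two periodic points has infinitely many. Bai and Xu \cite{BX1} carried this dichotomy over to compact toric manifolds. Here we show that in dimension four no hypothesis on the manifold is needed.

\begin{thma}\label{thmA}
Let $X$ be a closed connected symplectic four-manifold and let $\phi$ be a Hamiltonian diffeomorphism of $X$ with finitely many periodic points. Then $X$ is rational, and $N(\phi)=\dim H_*(X)$.
\end{thma}

Here \emph{rational} means diffeomorphic to $S^2\times S^2$ or to $\mb{CP}^2\# m\ov{\mb{CP}}{}^2$ with $m\ge0$. We write $\Fix(\phi)$ for the set of fixed points with contractible orbit, and
\[
N(\phi)=\sum_{x\in\Fix(\phi)}\dim HF^{\loc}(\phi,x).
\]
Any coefficient field may be used (Remark \ref{rem:field}). No nondegeneracy is assumed.

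\begin{cor}
Let $\phi$ be a Hamiltonian diffeomorphism of a closed connected symplectic four-manifold $X$.
\begin{enumerate}
\item {\rm (Hofer--Zehnder conjecture \cite[p.~263]{HZ}, in the form of \cite{Sh1}.)} If $\phi$ has isolated fixed points and $N(\phi)>\dim H_*(X)$, then $\phi$ has infinitely many periodic points.
\item {\rm (Conley conjecture.)} If $X$ is not rational, then $\phi$ has infinitely many periodic points.
\end{enumerate}
\end{cor}

Rational surfaces have nonzero genus zero Gromov--Witten invariants, so the Chance--McDuff conjecture also holds in dimension four.

\subsection{Earlier work}

When quantum cohomology is semisimple, the Hofer--Zehnder conjecture is due to Shelukhin \cite{Sh1} in the monotone case and to Atallah--Lou \cite{AL} in the semipositive case. Bai and Xu reach toric manifolds by deforming the quantum product with divisor classes until it is semisimple. The same device works for rational surfaces. For every other four-manifold the point class stays nilpotent, and this method does not apply.

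The Conley conjecture was proved for tori by Hingston \cite{Hi}, for aspherical manifolds by Ginzburg \cite{Gi}, and for $c_1|_{\pi_2}=0$ by Ginzburg--G\"urel and Hein \cite{He}. The criterion of \cite{GG2} requires that no spherical class have both positive area and positive Chern number. It therefore leaves out all ruled surfaces and all non-minimal four-manifolds. Bai--Shelukhin--Wilkins--Xu \cite{BSWX}, extending \cite{Sh2,CGG2}, show that pseudo-rotations exist only on uniruled manifolds. That result concerns maps for which $N(\phi)$ is already minimal.

\subsection{Outline of the proof}

For rational $X$ we follow the scheme of \cite{Sh1,BX1}. The main work concerns the other manifolds. Call an isolated fixed point \emph{extremal} if one of the following holds.
\begin{enumerate}
\item[(E1)] All multipliers equal $1$, and a generating function has a strict local extremum.
\item[(E2)] The multipliers are $1,1,e^{\pm2\pi i\alpha_0}$ with $\alpha_0$ irrational, and the fixed point index is $1$.
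\end{enumerate}

\begin{thma}\label{thmB}
If $X$ is not rational and $\phi$ has finitely many periodic points, then $\Fix(\phi^k)$ contains an extremal fixed point for some $k\ge1$.
\end{thma}

As in \cite{Sh2,CGG2} and \cite[Theorem 1.6]{BSWX}, we compare the quantum Steenrod operation with the local equivariant pants product. The comparison must now allow a nonzero Floer differential, and we make it on the maximal minors of that differential. The resulting inequality can hold only if there is an extremal point or a special kind of elliptic point. We then show that the latter never contribute to the minors.

A point of type (E1) leads to a symplectically degenerate maximum, which is known to force infinitely many periodic points. For type (E2) we give a local argument.

\begin{thma}\label{thmC}
Let $0$ be a fixed point of type {\rm(E2)} of a $C^\infty$ symplectic germ $F$ on $\mb R^4$. Then every neighbourhood of $0$ contains a periodic orbit other than $0$.
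\end{thma}

The analogous question on surfaces is due to Le Roux; see \cite{Ya}.

\subsection{Outlook}

Theorem \ref{thmA} is confined to dimension four. It does not recover the toric theorem in higher dimensions, and we do not settle the general conjecture there. Besides the classification of ruled surfaces, the proof uses the short list of local Floer homologies in Corollary \ref{cor:weights}, which has no such counterpart in dimension six.

\subsection{Outline of the paper}

Sections \ref{sec:geom} and \ref{sec:floer} collect the geometric and Floer-theoretic input. Section \ref{sec:bars} treats rational surfaces. Sections \ref{sec:ineq} and \ref{sec:def} prepare the proof of Theorem \ref{thmB}. Theorems \ref{thmB} and \ref{thmA} are proved in Section \ref{sec:proof}. Sections \ref{sec:nf} and \ref{sec:orbits}, which use no Floer theory, prove Theorem \ref{thmC}.

\section{Geometric preliminaries}\label{sec:geom}

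For a ring $K$, let $\Lambda_{0,K}$ be the ring of series $\sum a_iT^{g_i}$ with $a_i\in K$ and $0\le g_i\to\infty$. \emph{Reduction} means setting all positive powers of $T$ to zero, and is denoted by a bar. For an odd prime $p$ put
\[
\Lambda_0=\Lambda_{0,\mb F_p},\quad \Lambda=\Lambda_0[T^{-1}],\quad R=\Lambda_{0,\mb F_p[[u]]},\quad \widehat R=\Lambda_{0,\mb F_p((u))}.
\]
The symbol $\langle\theta\rangle$ denotes the free module on $1,\theta$, and $|u|=2$, $|\theta|=1$.

Let $QH=H^*(X;\Lambda)$ with the quantum product. The \emph{Euler class} $\mf e\in H^*(X;\Lambda_0)$ is the image of the diagonal class under this product. Thus $\mf e=\sum\pm b_i*b_i^\vee$ for any dual bases of $QH$ consisting of even and odd elements. When $X$ is rational we twist all curve counts by a homomorphism $\chi\colon H_2(X;\mb Z)\to\mb Q^\times$, reduced mod $p$, so that a sphere of class $A$ has weight $\chi(A)T^{\omega(A)}$.

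\subsection{Rational surfaces}

The computation below is a special case of the blow-up argument of Bayer \cite{Ba}.

\begin{lemma}\label{lem:euler}
If $X$ is rational, there are $\chi$ and $C$ such that $T^C\in\mf e*H^*(X;\Lambda_0)$ for all large $p$.
\end{lemma}

\begin{proof}
The determinant of $\mf e*$ has the form $\sum_Ac_A\chi(A)T^{\omega(A)}$, where the integers $c_A$ are deformation invariants. Suppose some $c_A\ne0$. Choose $\chi$ so that the finitely many terms of least area have nonzero sum. This sum is nonzero mod $p$ for large $p$, and Cramer's rule gives the lemma.

Since $\operatorname{tr}(a*)=\int\mf e*a$, it remains to find one deformation of $\omega$ for which the untwisted algebra over $\mb Q$ is semisimple. This is clear for $S^2\times S^2$. Otherwise, by \cite{LL,MS}, we may take a blow-up of $\mb{CP}^2$ whose line $L$ has area $1$ and whose exceptional spheres $E_i$ have small area $\eta$. The classes with nonzero invariants are the $E_i$ and classes $dL-\sum a_iE_i$ with $d\ge1$, $a_i\ge0$ and $\sum a_i<3d$ \cite{GP}. The latter have area at least $d(1-3\eta)$. Use the basis
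\[
1,\qquad b_1=T^{-1/3}L,\qquad b_2=T^{-2/3}\pt,\qquad \varepsilon_i=T^{-\eta}E_i .
\]
All structure constants have nonnegative valuation. Classes with $d\ge2$ contribute positive valuation, and so do those with $d=1$, except in $b_1b_2$ and $b_2^2$. The nonzero reduced products among the $b_j,\varepsilon_i$ are
\[
b_1^2=b_2,\qquad b_1b_2=1-\textstyle\sum\varepsilon_i,\qquad b_2^2=b_1,\qquad\varepsilon_i^2=\varepsilon_i .
\]
The reduction is $\mb Q[b]/(b^3-1)\times\mb Q^m$. Hence the trace form is nondegenerate.
\end{proof}

\subsection{The other four-manifolds}

If $X$ is not rational, it is either \emph{irrational ruled}, meaning a possibly blown-up sphere bundle over a surface $\Sigma$ of positive genus, or \emph{non-ruled}. In a non-ruled manifold, every connected embedded symplectic surface with $c_1\ge1$ is an exceptional sphere \cite{MS}, \cite[Chapter 7]{Wen}.

Fix a generic compatible $J$. Every simple $J$-sphere has $c_1\ge1$. Smoothing singularities shows that, for non-ruled $X$, the simple $J$-spheres are disjoint exceptional spheres $E_1,\dots,E_m$.

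\begin{lemma}\label{lem:nonruled}
If $X$ is non-ruled, then
\[
QH=(\Lambda\varepsilon_0\oplus\mf n)\times\Lambda\varepsilon_1\times\dots\times\Lambda\varepsilon_m,
\]
where the $\varepsilon_j$ are idempotents and $\mf n$ is a nilpotent ideal with $\pt\in\mf n$ and $\mf n*\pt=0$.
\end{lemma}

\begin{proof}
The only quantum corrections are $a*b=a\cup b+\sum_ja(E_j)b(E_j)T^{\omega(E_j)}E_j$ for $a,b\in H^2$. Put $\varepsilon_j=T^{-\omega(E_j)}E_j-T^{-2\omega(E_j)}\pt$ and $\varepsilon_0=1-\sum_{j\ge1}\varepsilon_j$. Let $\mf n$ consist of the classes of positive degree that vanish on all $E_j$.
\end{proof}

Define $S\subset H^{\rm even}(X;\mb F_p)$ to be the span of $\pt$ if $X$ is non-ruled, and the span of $\pt$ and the fibre class if $X$ is irrational ruled. Let $\deg S$ be the sum of the degrees of these generators. In both cases
\begin{equation}\label{eq:degS}
\deg S=2\dim S+2 .
\end{equation}

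The quantum Steenrod operation $QSt\colon H^*(X;\Lambda_0)\to H^*(X)\otimes R\langle\theta\rangle$ is additive and Frobenius-linear \cite{SW}. Its reduction is the total Steenrod power. This sends an even class $a$ to a nonzero multiple of $u^{(p-1)|a|/2}a$, plus terms of higher degree in $H^*(X)$.

\begin{lemma}\label{lem:S}
We have $QSt(S)\subset S\otimes R$. If $Q$ is the matrix of $QSt$ on $S$, then the reduction of $\det Q$ is a nonzero multiple of $u^{(p-1)\deg S/2}$.
\end{lemma}

\begin{proof}
If $X$ is non-ruled, let $Y$ be a point off the $E_j$. Otherwise let $Y$ be an embedded $J$-sphere in the fibre class. Since $\pi_2(\Sigma)=0$, every sphere has zero intersection number with the fibre. So in both cases a $J$-sphere meeting $Y$ lies in $Y$.

The generators $a$ of $S$ are dual to submanifolds of $Y$, and $S$ is the annihilator of the cycles $b$ in $X\setminus Y$. Each coefficient of $\langle QSt(a),b\rangle$ counts perturbed $J$-spheres with $p$ marked points in $Y$ and one in $b$. As the perturbation tends to zero, such spheres would converge to a connected $J$-curve meeting both $Y$ and $b$. There is no such curve, so the coefficient vanishes. The $\theta$-terms vanish by parity. Finally, $\ov Q$ is triangular.
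\end{proof}

\section{Floer-theoretic preliminaries}\label{sec:floer}

In Sections \ref{sec:floer}--\ref{sec:def} we assume that $\bigcup_k\Fix(\phi^k)$ is finite. Call $\phi$ \emph{perfect} if $\Fix(\phi^k)=\Fix(\phi)$ for all $k\neq0$, and no multiplier at these points is negative or a root of unity other than $1$. Some iterate of $\phi$ is perfect. For perfect $\phi$, the number $N=N(\phi^k)$ is independent of $k$ \cite{GG1}.

\subsection{Local Floer theory}

We use the cohomological grading, which is the Morse index for small autonomous Hamiltonians. Choose the sign of the mean index $\Delta$ so that
\[
s(\xi):=|\xi|-\Delta(x)\in[0,4]
\]
for homogeneous $\xi\in HF^\loc(\phi^k,x)$. We call $s(\xi)$ the \emph{weight}. It does not depend on the capping.

Let $W$ be the generalized $1$-eigenspace of the linearization. The germ deforms, keeping its linear part and a uniformly isolated fixed point, to the product of a germ on $W$ and a linear map. Hence $HF^\loc$ is a shift of the local Morse homology of a generating function $g$ on $W$ \cite{Gi,GG1}. For perfect $\phi$, the Conley--Zehnder indices of linear maps give the following. A class of Morse degree $j$ has
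\begin{equation}\label{eq:weight}
s=j+\nu+\sum_i2\{k\alpha_i\},\qquad |\xi|\equiv j+\nu\pmod 2 .
\end{equation}
Here $2\nu$ is the number of multipliers off the unit circle, the $\alpha_i$ are the signed irrational rotation numbers of $D\phi(x)$, and $\{\cdot\}$ is the fractional part.

\begin{cor}\label{cor:weights}
Let $\phi$ be perfect, and suppose that $\Fix(\phi^k)$ has no extremal point. Then every odd local class has weight in $[1,3]$. Every even local class has weight $2$, unless its fixed point is nondegenerate and elliptic, in which case the weight is $2\{k\alpha_1\}+2\{k\alpha_2\}$.
\end{cor}

\begin{proof}
If $W\neq0$, the degrees $j=0$ and $j=\dim W$ occur only when $g$ has a strict extremum. When also $\nu=0$, this makes the point extremal, since the index is the Euler characteristic of $HF^\loc$. Now inspect \eqref{eq:weight}.
\end{proof}

\begin{rem}\label{rem:field}
The integral local Morse groups $M_j(g)$ are torsion-free when $\dim W\le4$. Indeed, $M_0$ is free. The group $M_1$ embeds in an $H_0$, because small loops are contractible in a Gromoll--Meyer neighbourhood. Duality identifies the torsion of $M_j(g)$ with that of $M_{\dim W-1-j}(-g)$. So $N(\phi)$ is independent of the field.
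\end{rem}

\subsection{The Floer package}

Four-manifolds are semipositive, so Floer theory is defined over $\mb F_p$. We use the minimal complexes of \cite{Sh1,Su,AL} and \cite[Section 3]{BSWX}. They are obtained by perturbing $\phi$, giving each perturbed orbit the action of the orbit it came from, and applying homological perturbation to the local complexes. As in \cite{BX1}, the twist $\chi$ changes only the weights of curves. We use the following properties.

\smallskip
\noindent{\bf(F1)} For $k\ne0$ there is a $\mb Z/2$-graded complex
\[
C_k=\bigoplus_{x\in\Fix(\phi^k)}HF^\loc(\phi^k,x)\otimes\Lambda_0,\qquad H(C_k)\otimes\Lambda=QH .
\]
Its differential $d_k$ is divisible by $T^{\delta(k)}$, where $\delta(k)>0$ is independent of $p$ and $\chi$. The complex is a direct sum of rank one complexes and $(N(\phi^k)-\dim H_*(X))/2$ complexes $y\mapsto T^\beta z$, called \emph{bars} of length $\beta$. The ordered bar lengths, padded with zeros, are Lipschitz in $k$ by Hofer continuity \cite{UZ}. We put $C_0=H^*(X;\Lambda_0)$ and write $L_k$ for the image of $H(C_k)$ in $QH$.

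\smallskip
\noindent{\bf(F2)} There are chain maps $C_k\otimes C_l\to C_{k+l}$. On cohomology they are associative, graded commutative and unital, and they induce the quantum product. The complex $C_{-k}$ is dual to $C_k$, compatibly with the summands and with the Poincar\'e pairing. If $k,l,k+l\ne0$, the reduced product is the direct sum of the local products. If $x$ is nondegenerate for all iterates, with generators $x^k$, and $|x^k|+|x^l|=|x^{k+l}|$, then the local product is $x^kx^l=\pm x^{k+l}$, because the constant solution is regular \cite{Se,CGG1}.

\smallskip
\noindent{\bf(F3)} For a finite covering of $X$, lifting the Hamiltonian and all Floer data gives a chain map $C_k\to\widetilde C_k$. It induces the pullback on $QH$, and its reduction sends a local class to the sum of its lifts.

\smallskip
\noindent{\bf(F4)} Let $\psi=\phi^k$. Suppose that $\Fix(\psi^p)=\Fix(\psi)$ and that no multiplier of $\psi$ at these points is a primitive $p$-th root of unity. Then the $\mb Z/p$-equivariant Floer complex has a model
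\[
\mc E=\bigoplus_xHF^\loc(\psi^p,x)\otimes R\langle\theta\rangle
\]
with $R$-linear differential of zero reduction. The quotient $\mc E/u\mc E$ is the cone of an endomorphism of $C_{pk}$, and $H(\mc E)[T^{-1}]=H^*(X)\otimes R[T^{-1}]\langle\theta\rangle$. The equivariant pants product is a chain map $P$ from the Tate complex of $C_k^{\otimes p}$ to $\mc E\otimes\widehat R$. Its reduction is a quasi-isomorphism and is the sum of the local products, which preserve the $\mb Z$-gradings. For a cycle $a$, the class of $P(a^{\otimes p})$ is $QSt(a)$.

\smallskip
For (F4) see \cite{Se,SZ,Sh1,Su}. For the comparison with $QSt$ see \cite[Theorems H--J]{BX2} and \cite[Sections 2--3]{BSWX}.

\section{Bar lengths}\label{sec:bars}

We first put the quasi-Frobenius isomorphism of \cite{Sh1} in matrix form. Let $C_k^{(p)}$ be the base change of $C_k$ along Frobenius.

\begin{lemma}\label{lem:Pi}
Under the hypotheses of {\rm(F4)} there is an isomorphism of complexes
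\[
\Pi\colon\big(C_k^{(p)}\otimes\widehat R\langle\theta\rangle,d'\big)\to\mc E\otimes\widehat R
\]
with the following properties.
\begin{enumerate}
\item For each bar $y\mapsto T^\beta z$, the map $d'$ sends $y$ and $\theta y$ to nonzero constant multiples of $T^{p\beta}u^{-(p-1)/2}z$ and $T^{p\beta}u^{-(p-1)/2}\theta z$. It kills the other generators.
\item For a cycle $a$, the element $\Pi(a^{(p)})$ represents $QSt(a)$.
\item In homogeneous bases of the local homologies,
\[
\ov\Pi=D_1MD_2\cdot\operatorname{diag}\big(u^{p\,s(\xi)/2}\big),
\]
where $M$ is an invertible constant matrix and $D_1,D_2$ are diagonal, with entries formal powers $u^c$, $|c|\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $C_k$ as in (F1). The mixed summands of $C_k^{\otimes p}$ are induced from the trivial group, so their Tate complexes are contractible. By homological perturbation, the Tate complex of the $p$-th power of a bar has a model generated by $y^{\otimes p}$, $z^{\otimes p}$ and their $\theta$-multiples. This model is homogeneous for degree and for energy, and it is acyclic once $T$ is inverted. That forces (1).

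Let $\Pi$ be the inclusion of these models followed by $P$. Its reduction is invertible by (F4), so $\Pi$ is invertible. The map $\xi\mapsto\xi^{\otimes p}$ is additive in Tate cohomology. This gives (2), and shows that $\ov\Pi$ is a sum of local maps, homogeneous when $\xi^{(p)}$ has degree $p|\xi|$. The mean index is multiplied by $p$ under iteration. So the entry from $\theta^i\xi$ to $\theta^j\xi'$ is a constant times $u^{(ps(\xi)+i-s(\xi')-j)/2}$. This is (3).
\end{proof}

\begin{cor}\label{cor:long}
Under the hypotheses of {\rm(F4)}, if $T^\beta$ divides $d_k$, then $T^{p\beta}$ divides $d_{pk}$. Consequently, if $\phi$ is perfect and $c>0$, then $T^c$ divides $d_l$ whenever $|l-p^m|\le c$ and $m$ is large.
\end{cor}

\begin{proof}
By Lemma \ref{lem:Pi}, $T^{p\beta}$ divides the differential of $\mc E$. Set $u=0$ to get the first claim. For perfect $\phi$, all bars of $C_{p^m}$ therefore have length at least $p^m\delta(1)$. The number of bars of $C_l$ is independent of $l\neq0$, and their lengths are Lipschitz in $l$.
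\end{proof}

The next lemma is a form of the boundary depth bound of \cite{Sh1}.

\begin{lemma}\label{lem:torsion}
The class $\mf e$ annihilates the torsion of $H(C_k)$ for every $k$.
\end{lemma}

\begin{proof}
Lift dual bases of $L_k$ and $L_{-k}$ to $y_i\in H(C_k)$ and $y_i'\in H(C_{-k})$. Then $\mf e=\sum\pm y_iy_i'$. If $t\in H(C_k)$ is torsion, then $y_i't$ is torsion in the free module $C_0$, hence zero.
\end{proof}

\begin{prop}\label{prop:rational}
If $X$ is rational and $\phi$ has finitely many periodic points, then $N(\phi)=\dim H_*(X)$.
\end{prop}

\begin{proof}
For large $p$, (F4) applies with $k=1$. If $C_1$ has a bar, then $C_p$ has a bar of length at least $p\delta(1)$. By Lemmas \ref{lem:euler} and \ref{lem:torsion}, all bars have length at most $C$. This is a contradiction for large $p$.
\end{proof}

\section{An inequality from $\mb Z/p$-equivariant Floer theory}\label{sec:ineq}

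In this section and the next, $X$ is not rational and $\phi$ is perfect. Let $r$ be the number of bars. Fix $k\ne0$ and consider the direct summands
\[
B\subset Z_S\subset Z\subset C_k .
\]
Here $Z$ consists of the cycles, $Z_S$ of the cycles with class in $S\otimes\Lambda$, and $B$ of the cycles that vanish in $QH$.

Fix homogeneous bases of the local homologies. A \emph{source set} is a set of basis vectors projecting to a basis of $\ov C_k/\ov Z$. A \emph{target set} for a subspace $V\subset\ov C_k$ is a set of basis vectors whose coordinate functions restrict to a basis of $V^*$. Write $s(A)$ for the total weight of a set $A$.

\begin{prop}\label{prop:ineq}
Let $A$ be a source set, and let $A'$ and $A''$ be target sets for $\ov B$ and $\ov{Z_S}$. Then, with an absolute constant $C$,
\[
s(A')+s(A'')-2s(A)-2r\ \ge\ \deg S-CN/p .
\]
\end{prop}

\begin{proof}
For the generators $a$ of $S$, choose representing cycles $\iota(a)\in\mc E[T^{-1}]$ and $\iota'(a)\in C_k\otimes\Lambda$. Define
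\[
D(e,a)=de+\iota(a),\qquad D'(e,a)=d'e+\iota'(a)^{(p)} .
\]
Over the field $\widehat R[T^{-1}]$, both maps have rank $\rho=2r+\dim S$. By Lemmas \ref{lem:S} and \ref{lem:Pi}(2), the maps $\Pi D'$ and $D(\Pi\oplus Q)$ differ by a map from $S$ to the image of $d$. Hence
\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^\rho D\circ\bigwedge^\rho(\Pi\oplus Q)=\bigwedge^\rho\Pi\circ\bigwedge^\rho D' .
\end{equation}

Let $\sigma$ and $\sigma'$ be the coefficients of the lowest powers of $T$ in $\bigwedge^\rho D$ and $\bigwedge^\rho D'$. Since $D$ is defined over $R[T^{-1}]$, \emph{the entries of $\sigma$ lie in $\mb F_p[[u]]$}.

By Lemma \ref{lem:Pi}(1), $\sigma'$ is $u^{-r(p-1)}$ times a constant tensor. This tensor is the product of the Pl\"ucker vectors of $\ov{Z_S}$, of $\theta\ov B$, and of two copies of $(\ov C_k/\ov Z)^*$. In particular, its entry with sources $A,\theta A$ and targets $A'',\theta A'$ is nonzero.

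Now solve \eqref{eq:wedge} for $\sigma$, using Lemmas \ref{lem:Pi}(3) and \ref{lem:S}. The matrix $M$ does not change the least $u$-order among the entries of a tensor, and $D_1,D_2$ change it by $O(N)$. So some entry of $\sigma$ has order at most
\[
\frac p2\big(s(A')+s(A'')-2s(A)\big)-r(p-1)-\frac{p-1}2\deg S+O(N).
\]
This number is nonnegative. Divide by $p/2$.
\end{proof}

\section{Definite fixed points}\label{sec:def}

For a nondegenerate elliptic point $x\in\Fix(\phi)$, put
\[
K_\epsilon(x)=\big\{l\in\mb Z:\ \{l\alpha_1\},\{l\alpha_2\}\in(0,\epsilon)\big\}.
\]
Call $x$ \emph{definite} if $K_\epsilon(x)\neq\emptyset$ for all $\epsilon>0$. Each $K_\epsilon(x)$ then has bounded gaps, because a torus rotation is minimal on its orbit closure. By \eqref{eq:weight} and (F2), in the reduction,
\begin{equation}\label{eq:prod}
x^kx^l=\pm x^{k+l}\qquad\text{if }l\in K_\epsilon(x)\text{ and }\{k\alpha_i\}+\epsilon<1\text{ for }i=1,2 .
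\end{equation}
Definite points can have weight close to $0$ or $4$. We show that they do not enter Proposition \ref{prop:ineq}.

\begin{lemma}\label{lem:B}
If $x$ is definite and $k\ne0$, then the $x^k$-coordinate vanishes on $\ov B$, and $x^k\in\ov Z$.
\end{lemma}

\begin{proof}
Let $w\in B$, say $T^\beta w=dy$. Take $\epsilon$ as in \eqref{eq:prod}, and take $l\in K_\epsilon(x)$ at bounded distance from $p^m$. For large $m$, Corollary \ref{cor:long} shows that $T^{\beta+1}$ divides $d_l$ and $d_{k+l}$. It therefore divides
\[
T^\beta wx^l=d(yx^l)\pm y\,dx^l .
\]
So $wx^l$ has zero reduction. By \eqref{eq:prod}, the $x^k$-coordinate of $\ov w$ vanishes. The second claim follows from the first for $-k$, since $Z\subset C_k$ is the annihilator of $B\subset C_{-k}$.
\end{proof}

\begin{lemma}\label{lem:ZS}
Suppose that $X$ is irrational ruled, or that $X$ is non-ruled and $r>0$. If $x$ is definite, then the $x^k$-coordinate vanishes on $\ov{Z_S}$.
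\end{lemma}

\begin{proof}
Let $X$ be irrational ruled, and let $\widetilde X\to X$ be induced by a connected $p$-fold cover of $\Sigma$. Both generators of $S$ pull back to multiples of $p$, hence to zero. So the map of (F3) sends $Z_S$ into $\widetilde B$. The lift of $\phi$ is perfect and the lifts of $x$ are definite. Apply Lemma \ref{lem:B} on $\widetilde X$.

Now let $X$ be non-ruled, and suppose that $a\in Z_S$ has a unit $x^k$-coordinate. Choose $\epsilon$ with $\{k\alpha_j\}+2\epsilon<1$. For each $m$ choose $l,l'\in K_\epsilon(x)$ at bounded distance from $p^m$ and $-p^m$. Then $i=l+l'$ is nonzero and takes finitely many values. Below, $C$ denotes constants independent of $m$.

By Lemma \ref{lem:B} there are cycles $z\in C_l$ and $z'\in C_{l'}$ with reductions $x^l$ and $x^{l'}$. Put $y=zz'\in H(C_i)$, and write $\varepsilon_0*y\in\lambda\varepsilon_0+\mf n$ as in Lemma \ref{lem:nonruled}. By \eqref{eq:prod}, the cycle $(az)z'$ has a unit $x^{k+i}$-coordinate. By Lemma \ref{lem:B}, its class $\lambda[a]$ is then primitive in the lattice $L_{k+i}$. So $\lambda\neq0$, and its valuation takes finitely many values.

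Since $y\in L_i$ is bounded and $\mf n$ is nilpotent, the inverse of $\varepsilon_0*y$ in $\varepsilon_0QH$ is bounded. Thus $y^\sharp y=T^C\varepsilon_0$ for some $y^\sharp\in H(C_{-i})$.

Let $t\in H(C_l)$ be torsion. Then $z't$ is torsion in $H(C_i)$, so $T^Cz't=0$. Multiplying by $y^\sharp z$ gives $(T^C\varepsilon_0)t=0$. For $j\ge1$, the product $\mf e*\varepsilon_j=\varepsilon_j/\int\varepsilon_j$ is nonzero, so Lemma \ref{lem:torsion} gives $(T^C\varepsilon_j)t=0$. Hence $T^Ct=0$. The bars of $C_l$ are thus bounded as $m\to\infty$. Since $r>0$, this contradicts Corollary \ref{cor:long}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Replace $\phi$ by a perfect iterate, and suppose that no $\Fix(\phi^k)$ has an extremal point. By Corollary \ref{cor:weights}, all weights for $k=1$ are at most $4-c$, where $c\in(0,1)$ is independent of $p$. Choose $p$ with $CN/p<c$, where $C$ is the constant of Proposition \ref{prop:ineq}.

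If $X$ is non-ruled and $r=0$, that proposition with $k=1$ gives a class of weight at least $4-CN/p$. This is a contradiction.

In the remaining cases Lemma \ref{lem:ZS} applies. Choose $\epsilon<1/(8N)$ so that $K_\epsilon(x)=\emptyset$ for every nondegenerate elliptic point that is not definite. Choose $k\geq1$ so that $k\alpha$ is within $\epsilon$ of $\mb Z$ for every rotation number $\alpha$. At such a point neither $k$ nor $-k$ lies in $K_\epsilon(x)$. So one of the numbers $\{k\alpha_i\}$ is near $0$ and the other is near $1$. Hence every even class at a point that is not definite has $|s-2|<2\epsilon$.

Take $A,A',A''$ as in Proposition \ref{prop:ineq}. By Lemmas \ref{lem:B} and \ref{lem:ZS}, none of them contains the generator of a definite point. Suppose $A$ has $r_0$ even and $r_1$ odd elements, so that $r=r_0+r_1$. Since $d_k$ is odd, $A'$ has $r_0$ odd and $r_1$ even elements. The set $A''$ has $r_0$ odd and $r_1+\dim S$ even elements. By Corollary \ref{cor:weights},
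\begin{align*}
s(A)&\ge2r_0+r_1-2N\epsilon,\\
s(A')&\le3r_0+2r_1+2N\epsilon,\\
s(A'')&\le3r_0+2r_1+2\dim S+2N\epsilon .
\end{align*}
Proposition \ref{prop:ineq} now gives $\deg S\le2\dim S+8N\epsilon+CN/p<2\dim S+2$. This contradicts \eqref{eq:degS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{prop:rational}, it suffices to rule out non-rational $X$. If $c_1$ vanishes on $\pi_2(X)$, every Hamiltonian diffeomorphism has infinitely many periodic points \cite{He}. Otherwise, pass to a perfect iterate for which every unipotent point of $\Fix(\phi)$ has a capping of mean index zero. This is possible because the mean indices of such points are integers.

By Theorem \ref{thmB}, some $\phi^k$ has an extremal point. Type (E2) is excluded by Theorem \ref{thmC}. A point of type (E1) has mean index zero and nonzero rational local Floer cohomology in degree $4$, either for $\phi^k$ or for $\phi^{-k}$. It is thus a symplectically degenerate maximum. On any closed symplectic manifold, such a point forces infinitely many periodic points \cite[Theorem 1.17]{BSWX}.
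\end{proof}

\section{Partially degenerate fixed points I. A normal form}\label{sec:nf}

Let $F$ be as in Theorem \ref{thmC}. Use symplectic coordinates $(w,z)\in\mb R^2\times\mb C$ in which $DF(0)$ is unipotent in $w$ and equals $e^{2\pi i\alpha_0}$ in $z$. Put $I=\pi|z|^2$, with flow $z\mapsto e^{2\pi it}z$. Write $\Phi_H$ for the time-one map of $H$.

The next result is an averaging theorem in the spirit of \cite{Ne}, with the displacement of $F$ as the small parameter.

\begin{prop}\label{prop:nf}
For every $n$ there are symplectic coordinates near $0$ and a smooth function $H(w,I)$, polynomial in $I$, with the following properties.
\begin{enumerate}
\item The derivatives of $F-\Phi_H$ of order at most $n$ at $x$ are $O(|F(x)-x|^n)$.
\item $\partial_IH(0,0)=\alpha_0$, and $f:=H(\cdot,0)$ has a degenerate critical point at $0$, with $f(0)=0$.
\item If $n\ge2$, this critical point is isolated and is a strict local extremum.
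\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: preparation.} The $z$-component of $F(x)-x$ vanishes transversally along a surface tangent to the $w$-plane. On this surface the displacement is an $\mb R^2$-valued map $D_0$. Its only zero is the origin, and that zero is degenerate. The least singular value of $dD_0$ is therefore $O(|D_0|^{1/2})$, since otherwise Newton's method would give a nondegenerate zero.

Straighten the surface symplectically to $\{z=0\}$, and put $D(w)=F(w,0)-(w,0)$. Then $D$ is a smooth injective matrix times $D_0$. Hence
\begin{equation}\label{eq:prep}
|z|\le C|F(w,z)-(w,z)|,\qquad |dD(w)e|\le C|D(w)|^{1/2}
\end{equation}
for some unit vector $e$ depending on $w$.

The $zz$-block of $DF(w,0)$ is conjugate, by a smooth $U(w)\in SL_2(\mb R)$ with $U(0)={\rm id}$, to a positive multiple of a rotation $e^{2\pi i\alpha(w)}$. Conjugate $F$ by the time-one map of a Hamiltonian, quadratic in $z$, that induces $U(w)$ on the normal planes. Then \eqref{eq:prep} persists, and the block is a positive multiple of $e^{2\pi i\alpha(w)}$ up to $O(|D(w)|)$.

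\emph{Step 2: boxes.} Let $\epsilon$ be small and let $w_0$ be near $0$, with $|D(w_0)|\le\epsilon^8$. Complete $e$ to a positive orthonormal frame $e,e'$. The \emph{box chart} is
\[
(a,b,\zeta)\mapsto(w_0+\epsilon^4ae+\epsilon^6be',\ \epsilon^5\zeta).
\]
It multiplies the symplectic form by $\epsilon^{10}$, so we divide Hamiltonians by $\epsilon^{10}$ when passing to it. We write $\mc O(\epsilon^j)$ for an error that is $O(\epsilon^j)$ in all box charts, uniformly, with any fixed number of derivatives on any fixed ball. For a Hamiltonian this refers to its differential.

We claim that $F=\rho+\mc O(\epsilon)$, where $\rho={\rm id}\times e^{2\pi i\alpha(w_0)}$. In the chart, the constant term and the nonlinear terms are $O(\epsilon^2)$. The linear entries from $e'$ to $e$, from $e'$ to $z$, and from $z$ to $e$ gain at least a factor $\epsilon$. Next, $DF\,e=e+O(\epsilon^4)$ by \eqref{eq:prep}. Since $F$ is symplectic, $\omega(DF\,v,e)=\omega(v,e)+O(\epsilon^4)$ for unit vectors $v$. These two estimates control the column of $e$ and the row of $e'$. They also show that the $zz$-block has determinant $1+O(\epsilon^4)$. The claim follows.

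\emph{Step 3: averaging.} Keep the box charts fixed. Suppose that
\[
F=\Phi_H+\mc O(\epsilon^j),\qquad H=H(w,I)=\alpha(w)I+\mc O(\epsilon).
\]
By Step 2 this holds for $j=1$. Let $G=\Phi_H^{-1}F$. The boxes at $w_0=0$ show that $G$ fixes $0$ with unipotent derivative. So there is a function $g$ near $0$ with
\[
G(x)-x=X_g\big(\tfrac12(x+G(x))\big).
\]
This relation keeps its form in every box chart. Hence $g=\mc O(\epsilon^j)$ and $G=\Phi_g+\mc O(\epsilon^{2j})$.

Expand $g=\sum_{a+b\le j+2}g_{ab}(w)z^a\bar z^b+\mc O(\epsilon^{j+1})$. Each term of the sum is $\mc O(\epsilon^j)$. Since $\alpha_0$ is irrational, near $0$ we can define
\[
g_0=\sum_ag_{aa}|z|^{2a},\qquad \kappa=\sum_{a\ne b}\frac{g_{ab}(w)z^a\bar z^b}{e^{2\pi i(a-b)\alpha(w)}-1}.
\]
Both are $\mc O(\epsilon^j)$, and $\kappa\circ\rho-\kappa=g-g_0+\mc O(\epsilon^{j+1})$. Therefore
\[
\Phi_\kappa^{-1}F\Phi_\kappa=\Phi_H\Phi_{g+\kappa-\kappa\circ\rho}+\mc O(\epsilon^{j+1})=\Phi_{H+g_0}+\mc O(\epsilon^{j+1}).
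\]
Repeat until $j=14n$. The total change of coordinates is ${\rm id}+\mc O(\epsilon)$.

\emph{Step 4: conclusion.} Let $x$ have displacement $\delta$, and let $(w_0,z_0)$ be the same point in the coordinates of Step 1. By \eqref{eq:prep}, $|z_0|$ and $|D(w_0)|$ are at most $C\delta$. So $x$ lies in a fixed ball of the box chart at $w_0$ with $\epsilon=(C\delta)^{1/8}$. The derivatives in (1) are then $O(\epsilon^{j-6n})=O(\delta^n)$. Taking $w_0=0$ and $\epsilon\to0$ gives (2), after subtracting a constant from $H$.

If $n\ge2$, then by (1) the origin is an isolated fixed point of $\Phi_H$ of index $1$. The same holds for $\Phi_f$, since the normal direction is a nontrivial rotation. The linear part of $X_f$ is nilpotent, so $X_f$ has no nonconstant orbits of period at most $1$ near $0$. Hence $X_f$, and so $\nabla f$, has an isolated zero of index $1$. In the plane this means a strict local extremum.
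\end{proof}

\section{Partially degenerate fixed points II. Periodic orbits}\label{sec:orbits}

Suppose that some neighbourhood of $0$ contains no periodic orbit of $F$ other than $0$. We shall find a family of closed curves of $H$ whose area grows linearly with the level of $f$. This will contradict the degeneracy of $f$.

\subsection{Choice of a level}

Apply Proposition \ref{prop:nf} for each $n\geq 2$. Replacing $(F,H,\alpha_0)$ by $(F^{-1},-H,-\alpha_0)$ and passing to a subsequence if necessary, assume that $f$ has a minimum. Its small sublevel sets $\{f\le\eta\}$ are discs. Let $A(\eta)$ be their area.

The Hessian of $f$ is degenerate, so $f\le C(|a|^3+b^2)$ in suitable linear coordinates. Hence $A(\eta)\ge c\eta^{5/6}$. For large $\lambda$, the function $A(\eta)-\lambda\eta^{7/8}$ thus has a positive maximum at a point $h$, and $h\to0$ as $\lambda\to\infty$. The orbit $\{f=h\}$ has period $\tau_0=A'(h)=\frac78\lambda h^{-1/8}$. For large $\lambda$,
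\begin{equation}\label{eq:level}
1\le\tau_0\le h^{-1},\qquad A(h)\ge\tau_0h,\qquad A''(h)\le-1,
\end{equation}
\begin{equation}\label{eq:concave}
A(th)\le A(h)+\tfrac87\tau_0h\,(t^{7/8}-1)\qquad(0<t\le4).
\end{equation}

Put $K=1/\operatorname{dist}(\alpha_0,\mb Z)$. For each $n$, take $\lambda$ so large that $h=h_n\le1/n$ and $\|H\|_{C^n}\le1/h$. We also require that $\{f\le4h,\ I\le2Kh\}$ lie in the given neighbourhood, and that on this set
\begin{equation}\label{eq:small}
|\partial_IH-\alpha_0|\le1/n,\qquad \|F-\Phi_H\|_{C^n}\le h^{n/4}.
\end{equation}
This is possible because the displacement there is $O(\sqrt h)$.

All objects below are sequences indexed by $n$. A quantity is \emph{moderate} if it is $O(h^{-C})$ for some $C$, and \emph{negligible} if it is $O(h^C)$ for every $C$. For functions, we require this of each derivative. Thus $H$ is moderate and $F-\Phi_H$ is negligible. A number that is not negligible has moderate inverse along a subsequence. By interpolation, a moderate function with negligible values on a ball or half-ball of radius $h^C$ has negligible derivatives.

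\subsection{Regular orbits}

Consider closed orbits $\gamma\subset\{f\le3h\}$ of the planar Hamiltonian $H(\cdot,I)$, with $0\le I\le Kh$, period at most $h^{-2}$, and $\nabla_wH$ pointing outwards. Call $\gamma$ \emph{regular} if its least speed $\min_\gamma|\nabla_wH|$ has moderate inverse.

In the frame $X_H,\ \nabla_wH/|\nabla_wH|^2$, the linearized planar flow is a shear, whose rate is at most $C\|H\|_{C^2}/|\nabla_wH|^2$. So along a regular orbit it is moderate for moderate times. The variational equations give the same for all higher derivatives, including those in $I$. Hence $\gamma$ belongs to a family of closed orbits parametrized by $I$ and the energy $\eta$, in a ball of radius $h^C$. The enclosed area $\Psi(\eta,I)$ is a moderate function. The period and the total rotation of $z$ in one period are
\[
\tau=\Psi_\eta,\qquad\Theta=\oint\partial_IH\,dt=-\Psi_I .
\]

The next lemma is a quantitative version of the argument of Birkhoff--Lewis and Weinstein \cite{BL,We}.

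\begin{lemma}\label{lem:closing}
Let $\gamma$ be regular, with $I=0$ or $1/I$ moderate, and put $\Gamma=\gamma\times\{\pi|z|^2=I\}$. Let $k\geq1$ be a moderate integer such that $\Phi_H^k$ fixes $\Gamma$ pointwise. Then $D\Phi_H^k-{\rm id}$ cannot have a moderate left inverse on the normal bundle of $\Gamma$.
\end{lemma}

\begin{proof}
Suppose it does. We have $F^k=\Phi_H^kG_k\cdots G_1$ with $G_j=\Phi_H^{-j}F\Phi_H^{j-1}$. The maps $G_j-{\rm id}$ are uniformly negligible on an $h^C$-neighbourhood of $\Gamma$. Hence so is $F^k-\Phi_H^k$, on a smaller such neighbourhood.

The map $D\Phi_H^k$ is symplectic with fixed space $T\Gamma$. So the range of $D\Phi_H^k-{\rm id}$ is $(T\Gamma)^\omega$, whose orthogonal complement is $iT\Gamma$. By the implicit function theorem there is a normal vector field $\nu$ along $\Gamma$, negligible in $C^1$, such that
\[
x'-x\in iT_y\Gamma,\qquad\text{where }x=y+\nu(y),\quad x'=F^k(x).
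\]
The one-form $\omega(x'-x,dx+dx')$ on $\Gamma$ is exact, because $F$ is exact symplectic on a ball. So it vanishes at some $y$. There $dx+dx'$ is negligibly close to twice the inclusion of $T_y\Gamma$, which forces $x'=x$. This is a periodic point of $F$ near $\Gamma$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lem:deg}
At a regular orbit the following hold.
\begin{enumerate}
\item $\det\operatorname{Hess}\Psi$ is negligible.
\item If $I=0$ and $1/\tau_\eta$ is moderate, the distance from $\Theta_\eta/\tau_\eta$ to $\mb Z$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then along a subsequence $(\eta,I)\mapsto(\tau,\Theta)$ has a moderate local inverse. At some nearby parameter with $I>0$ and $1/I$ moderate, we then have $(\tau,\Theta)=(k/m,l/m)$ with moderate integers $k,l,m$. The corresponding torus is fixed by $\Phi_H^k$, and along it
\[
D\Phi_H^k-{\rm id}=m\,(d\Theta\otimes X_I-d\tau\otimes X_H).
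\]
This contradicts Lemma \ref{lem:closing}.

If (2) fails, pass to a subsequence and use $\tau$ as a coordinate on $\{I=0\}$. Take a sufficiently large moderate $m$, and nearby periods $k/m$ and $(k+1)/m$. The two values of $m\Theta$ differ by $\Theta_\eta/\tau_\eta+O(h^{-C}/m)$. So for one of them, $e^{2\pi im\Theta}-1$ has moderate inverse. Along the corresponding circle, the derivative of the iterate minus the identity is this factor in $z$, and is $-m\,d\tau\otimes X_H$ in $w$. This again contradicts Lemma \ref{lem:closing}.
\end{proof}

Lemma \ref{lem:deg} holds for every sequence of regular orbits. It therefore holds uniformly over orbits with a common moderate bound on the inverse speed and, in (2), on $1/\tau_\eta$. We also need a criterion for regularity.

\begin{lemma}\label{lem:speed}
For every $C_0$ there is $M_0$ with the following property for large $n$. Let $\gamma$ be a closed orbit as above, enclosing area at least $h/4$. If $I=0$ or $|\tau_{\eta\eta}|\le h^{-C_0}$, then the speed on $\gamma$ is at least $h^{M_0}$.
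\end{lemma}

\begin{proof}
Here $C$ denotes absolute constants. Let $w\in\gamma$ have speed $v\le h^B$, with $B$ large. Let $L$ be the derivative of the planar vector field at $w$, so that $L^2=-(\det L)\,{\rm id}$. If $\det L\ge-h^4$, then $\|e^{tL}\|\le h^{-C}$ for $|t|\le h^{-2}$. The whole orbit would then stay within $vh^{-C}$ of $w$, contrary to the area bound. So $\det L<-h^4$. Newton's method gives a saddle within $vh^{-C}$ of $w$, with Hessian determinant at most $-h^4/2$. For $I=0$ there is no saddle, and we are done.

In general, such saddles have disjoint Morse charts $\{|x|,|y|\le\ell\}$, with $\ell=h^C$. In each chart $H={\rm const}+xy$ and the area form is $\pm\varrho\,dx\wedge dy$ with $\varrho>0$. The chart, its inverse and $\varrho^{\pm1}$ have $C^3$-norm at most $h^{-C}$. There are at most $h^{-C}$ charts. Fix $B$ so large that the speed on $\gamma$ is at least $h^B$ outside the half-size charts.

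A passage of $\gamma$ that meets a half-size chart, with $e=|xy|$, crosses the full chart in time
\[
\sigma(e)=\int_{\sqrt e}^{\ell}\varrho(x,e/x)\frac{dx}x+\int_{\sqrt e}^{\ell}\varrho(e/y,y)\frac{dy}y,
\]
after reflecting the coordinates if necessary. Differentiating twice gives
\[
\sigma''(e)=\varrho(0)e^{-2}+O(h^{-C}e^{-3/2})\ \ge\ h^Ce^{-2}-h^{-C}.
\]
The remaining arcs have speed at least $h^B$ and contribute $O(h^{-C})$ to $\tau_{\eta\eta}$. The leading terms of all passages have the same sign. So the bound on $\tau_{\eta\eta}$ bounds every $e$ from below by a power of $h$. The speed in a chart is at least $h^C\sqrt e$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

By \eqref{eq:level} and Lemma \ref{lem:speed}, the orbit $\gamma_0=\{f=h\}$ is regular, and $|\tau_\eta|\ge1$ there. Near any regular orbit with $1/\tau_\eta$ moderate, regard $\eta$ and $\Theta$ as functions of $(\tau,I)$. Then
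\begin{equation}\label{eq:legendre}
\eta_I=\Theta_\tau,\qquad \Theta_I=-\det\operatorname{Hess}\Psi/\tau_\eta .
\end{equation}
The first identity holds because $d(\Psi-\tau\eta)=-\eta\,d\tau-\Theta\,dI$.

By Lemma \ref{lem:deg} and interpolation, $\Theta_I$ is negligible with all its derivatives for $I\ge0$. For the same reason there is an integer $a$ such that, on $\{I=0\}$ near $\tau_0$, the function $\Theta_\tau-a$ is negligible with all its $\tau$-derivatives. Put
\[
I_1=\frac{h}{2|a-\alpha_0|}\le\frac{Kh}2 .
\]

We claim that $\gamma_0$ continues to orbits $\gamma_I$ of period $\tau_0$ for all $I\in[0,I_1]$. Choose $C_1$ so that $|\eta_\tau|^{\pm1}$ and $|\eta_{\tau\tau}|$ are at most $h^{-C_1}$ at $\gamma_0$. Let $M_0$ correspond to $C_0=4C_1+1$ in Lemma \ref{lem:speed}, and fix $M>\max(M_0,C_1)$. Let $[0,I_*]\subset[0,I_1]$ be the maximal interval on which the continuation exists and satisfies
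\begin{equation}\label{eq:boot}
\min_{\gamma_I}|\nabla_wH|\ge h^M,\qquad|\tau_\eta|\ge h^M,\qquad\gamma_I\subset\{f\le2h\}.
\end{equation}

On this interval, $\Theta$ and its $\tau$-derivatives are constant up to negligible errors. By \eqref{eq:legendre}, so are $\eta_\tau$ and $\eta_{\tau\tau}$. Up to negligible errors we also have $\eta=h+aI$ and $\Psi=A(h)+(a\tau_0-\Theta)I$. Put $\xi=(a-\alpha_0)I$, so that $|\xi|\le h/2$. By \eqref{eq:small}, $\Theta=(\alpha_0+o(1))\tau_0$ and $H-f=(\alpha_0+o(1))I$. Hence
\begin{equation}\label{eq:linear}
\Psi=A(h)+\tau_0\big(\xi+o(h)\big),\qquad f=h+\xi+o(h)\ \text{ on }\gamma_I .
\end{equation}
In particular $\Psi\ge h/4$ by \eqref{eq:level}. Also $|\tau_{\eta\eta}|=|\eta_{\tau\tau}/\eta_\tau^3|\le h^{-C_0}$, so Lemma \ref{lem:speed} applies. All three conditions in \eqref{eq:boot} therefore hold strictly at $I_*$. Thus $I_*=I_1$, which proves the claim.

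At $I=I_1$ we have $h+\xi=th$, where $t\in\{\frac12,\frac32\}$ is constant along a subsequence. By \eqref{eq:linear}, the curve $\gamma_{I_1}$ lies in the disc $\{f\le th+o(h)\}$. Compare its area in \eqref{eq:linear} with \eqref{eq:concave}, divide by $\tau_0h$, and let $n\to\infty$. We obtain
\[
t-1\le\tfrac87\,(t^{7/8}-1).
\]
This is false for $t\ne1$, by strict concavity. The contradiction proves Theorem \ref{thmC}, and completes the proof of Theorem \ref{thmA}. \qed

\end{document}
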